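\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\ov}{\overline}
\newcommand{\n}{\nabla}
\newcommand{\Si}{\Sigma}
\newcommand{\e}{\epsilon}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Condition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Construction of HRT surfaces]{Construction of Hubeny--Rangamani--Takayanagi Surfaces by Mean Curvature Flow}
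\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct extremal surfaces of codimension two with prescribed boundary at infinity in asymptotically anti-de Sitter spacetimes of any dimension $n+2\geq4$. We assume the null energy condition, null convexity of any free boundary, confinement in time, and that the data are transverse to a hypersurface orthogonal Killing field. No smallness or time symmetry is needed. In particular, every star-shaped entangling surface at the boundary of anti-de Sitter space bounds exactly one extremal surface.
\end{abstract}

\maketitle

\section{Introduction and notation}

This paper uses mean curvature flow to construct \emph{extremal surfaces}, that is, spacelike submanifolds of codimension two in a spacetime whose mean curvature vector vanishes. Hubeny, Rangamani and Takayanagi \cite{HRT}, extending \cite{RT}, proposed that the entropy of a region in the boundary of an asymptotically anti-de Sitter (AdS) spacetime is given by the area of an extremal surface with the same boundary. This presupposes the solution of an asymptotic Plateau problem. The normal bundle is Lorentzian, so the surface is a saddle point of area with infinite index and coindex. To our knowledge existence has been open for large data without time symmetry, even in AdS itself. We prove it for data transverse to a symmetry of the spacetime, which covers all star-shaped data in AdS.

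Wall's maximin construction \cite{Wall}, see also \cite{MWW}, is the standard argument for existence, but it does not supply the regularity of the optimal slice and surface. Explicit solutions are known for symmetric data, as in Hartman--Maldacena \cite{HM}, and for data on a light cone \cite{CTT}. General theorems are available when the problem reduces to one for hypersurfaces. In a static slice of AdS the asymptotic Plateau problem was solved by Anderson \cite{Anderson}. For star-shaped data Hardt and Lin \cite{HardtLin} obtained a unique smooth solution in every dimension, and Unterberger \cite{Unterberger} studied the flow of radial graphs. Maximal hypersurfaces were constructed by Bonsante and Schlenker \cite{BS} in AdS and by Chru\'sciel and Galloway \cite{CG} in asymptotically AdS spacetimes. The higher codimension results of \cite{LambertLotay,SST} require a definite normal bundle, while Andrews and Zhou \cite{AZ} allow an indefinite one for contracting convex submanifolds. In Euclidean space the Dirichlet problem for the minimal surface system may have no solution at all \cite{LO}.

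Our method comes from Lambert's construction of maximal hypersurfaces with a free boundary \cite{Lambert}. There, a sign condition on the second fundamental form of the timelike boundary controls the normal derivative of the gradient function. An estimate showing that the speed is of lower order than the gradient then allows Bartnik's weighted maximum principle \cite{Bartnik} to keep the flow spacelike. We apply this idea to a \emph{pair} of gradient functions, one for each null normal, with both normals scaled against a Killing field. In a null frame the linearised equation is a cooperative system, as Engelhardt and Fischetti observed \cite{EF}, and Lambert's sign condition makes the boundary condition cooperative too. At a maximum of the larger gradient function, the coupling produces exactly the term that the weighted estimate needs. The same structure bounds the speed, in place of the integral iteration of \cite{Lambert}, and also the curvature.

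Let $n\geq2$ and let $(M,\hat h)$ be a smooth spacetime of dimension $n+1$ with timelike boundary. We divide the components of $\partial M$ into two sets $\scri_M$ and $\Si_M$, either of which may be empty. Let $\rho\geq0$ be a smooth function on $M$ with zero set $\scri_M$, on which $\hat h(d\rho,d\rho)=1$. On $M\times\R$ we put
\begin{equation}\label{metric}
\hat g=\hat h+dz^2,\qquad \ov g=\rho^{-2}\hat g,\qquad \xi=\partial_z .
\end{equation}
The physical metric is $\ov g$. It has the Killing field $\xi$, the conformal boundary $\scri=\scri_M\times\R$ and the finite boundary $\Si=\Si_M\times\R$, with outward unit normal $\mu$. It may depend on time arbitrarily.

A spacelike $n$-plane is \emph{transverse} if the normal part $\xi^\perp$ of $\xi$ is nonzero and spacelike. Equivalently, it projects to a spacelike hyperplane in $TM$. A \emph{compatible initial surface} $\Gamma_0$ is the graph of a smooth function $z$ over a smooth spacelike Cauchy hypersurface $S_0\subset M$, meeting $\scri$ and $\Si$ perpendicularly with respect to $\hat g$. The \emph{entangling surface} is $\gamma=\Gamma_0\cap\scri$, and $\gamma_M$ is its projection to $M$. We consider surfaces $\Gamma_t$, parametrised by $\mathbf F(\cdot,t)$ and starting from $\Gamma_0$, such that
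\begin{equation}\label{MCF}
\begin{cases}
\partial_t\mathbf F=\bH&\text{where }\rho>0,\\
\partial\Gamma_t\subset\scri\cup\Si,\quad \Gamma_t\cap\scri=\gamma,&\\
\mu\in T\Gamma_t&\text{on }\Gamma_t\cap\Si .
\end{cases}
\end{equation}
Here $\bH$ is the mean curvature vector with respect to $\ov g$.

We write $\ip{\cdot}{\cdot}$ for $\ov g$. Bars and hats mark objects belonging to $\ov g$ and $\hat g$, and unmarked symbols refer to the metric induced by $\ov g$ on $\Gamma_t$. The projection of $\Gamma_t$ to $M$ is $S_t$.

\begin{theorem}\label{main}
Assume Conditions \ref{null} and \ref{foliation} below, and let $\Gamma_0$ be a compatible initial surface. Suppose that $S_t$ stays in a fixed compact subset of $M$ while the flow exists. This is automatic if $M\setminus(I^+(\gamma_M)\cup I^-(\gamma_M))$ is compact.

Then \eqref{MCF} has a uniformly transverse solution for all $t\geq0$. Every sequence $t_j\to\infty$ has a subsequence along which $\Gamma_{t_j}$ converges, smoothly on compact subsets of $\{\rho>0\}$, to an embedded acausal extremal surface $\Gamma_\infty$. This surface is $C^1$ up to $\scri$, satisfies $\Gamma_\infty\cap\scri=\gamma$, and is perpendicular to $\scri$ and $\Si$. It is locally area minimising in the spacelike hypersurface $S_\infty\times\R$.
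\end{theorem}

In AdS no confinement hypothesis is needed. We use the Poincar\'e model: the half space $\{r>0\}$ of Minkowski space $\R^{n+2}_1$, where $r$ is the last spatial coordinate, with $r^{-2}$ times the flat metric. We call $\gamma\subset\{r=0\}=\R^{n+1}_1$ \emph{star-shaped} if
\[\gamma=\{e^{z_\gamma(p)}p:\ p\in\gamma_M\},\]
where $\gamma_M$ is any smooth spacelike Cauchy hypersurface of the de Sitter space $\{p\cdot p=1\}\subset\R^{n+1}_1$, and $z_\gamma$ is any smooth function on $\gamma_M$.

\begin{theorem}\label{AdS}
Every star-shaped $\gamma$ bounds a smooth, embedded, acausal extremal $n$-ball $\Gamma$ in $AdS_{n+2}$. Any nonempty properly immersed extremal surface in $\{r>0\}$, whose closure in $\R^{n+2}_1$ is compact and meets $\{r=0\}$ only in $\gamma$, has image $\Gamma$. The flow \eqref{MCF} from any compatible initial surface with boundary $\gamma$ converges to $\Gamma$.
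\end{theorem}

When $\gamma_M$ is a round sphere at time zero this is the setting of \cite{HardtLin}. Corollary \ref{brane} gives an unconditional existence result in the eternal black brane. We do not treat data which are not transverse to a symmetry, and for these the existence problem remains open.

The proof is arranged as follows. Section \ref{RP} turns the flow into a parabolic system for two functions. In Section \ref{CS} we use light cones as comparison solutions to control the flow near $\scri$. Section \ref{EE} derives the cooperative system and bounds the speed. Section \ref{GE} contains the gradient estimate, Theorem \ref{Gradest}, and the curvature estimate which follows from it. In Section \ref{CT} we prove Theorems \ref{main} and \ref{AdS}.

We now give the two conditions. Our sign convention is $A^\Si(X,Y)=\ip{\ov\n_X\mu}{Y}$.

\begin{assumption}[Null curvature]\label{null}
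We have $\ov\Ric(k,k)\geq0$ for all null vectors $k$, and $A^\Si(k,k)\geq0$ for all null vectors $k$ tangent to $\Si$.
\end{assumption}

When $A^\Si$ has a timelike eigenvector, the second inequality is the curvature inequality of \cite[Condition 1]{Lambert}. It is also the null energy condition for an end-of-the-world brane \cite{Takayanagi}.

\begin{assumption}[Global hyperbolicity]\label{foliation}
We have $M=\Omega\times\R$ and $\hat h=-\psi^2d\tau^2+h_\tau$. Here $\Omega$ is a compact connected $n$-manifold, possibly with boundary, $\psi>0$, and the $h_\tau$ are Riemannian metrics on $\Omega$.
\end{assumption}

By \cite[Theorem 1.1]{AFS}, every connected globally hyperbolic spacetime with timelike boundary and compact Cauchy hypersurfaces has this form. We set $V=\psi^{-1}\partial_\tau$, so that $\rho V$ and $\rho\xi$ are $\ov g$-orthonormal.

A transverse plane has exactly two null normals $\ell_\pm$ with $\ip{\xi}{\ell_\pm}=1$, where $\ell_+$ is future directed and $\ell_-$ is past directed. For a normal vector $Y$ we write $Y_\pm=\ip{Y}{\ell_\pm}$. With $y=\frac12\ip{\xi^\perp}{\xi^\perp}>0$ we have
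\begin{equation}\label{frame}
\ip{\ell_+}{\ell_-}=y^{-1},\qquad Y=y(Y_-\ell_++Y_+\ell_-).
\end{equation}
The \emph{gradient functions} $f_\pm\geq1$ and the \emph{tilt} $v\geq1$ are defined by
\begin{equation}\label{tilt}
f_\pm=\mp\ip{V}{\ell_\pm},\qquad v^2=1+\rho^2|V^\top|^2=2y\rho^2f_+f_- .
\end{equation}
It follows that
\begin{equation}\label{heights}
|\n\tau|^2=\rho^2\psi^{-2}(v^2-1),\qquad |\n z|^2=\rho^2\Big(1-\frac{v^2}{f_+f_-}\Big).
\end{equation}

\begin{remark}\label{compactplanes}
We have $\rho^{-2}\ell_\pm=\xi+U_\pm$, where $U_+$ and $U_-$ are future and past unit timelike vectors of $\hat h$, and $f_\pm=|\hat h(V,U_\pm)|$. Every such pair determines a transverse plane. Hence $f_\pm$ are defined also at $\scri$, and a bound on them confines the tangent planes to a compact set of transverse planes.
\end{remark}

\begin{remark}\label{tensors}
Measure ambient tensors in the Riemannian metric obtained from $\ov g$ by reversing the sign of $d\tau^2$. Unit tangent vectors of $\Gamma_t$ then have length at most $\sqrt2v$, and $\ell_\pm$ have length $\sqrt2\rho f_\pm$. Where $\tau$ is bounded, the tensors $d\log\rho$, $\rho\ov\n V$ and $\rho\ov\n^2V$ are bounded, because $\hat g$ is smooth up to $\scri$.
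\end{remark}

\section{Rewriting the problem}\label{RP}

We write $\Gamma_t$ as the graph $(\tau,z)=u(x,t)=(u^1,u^2)$ over $\Omega$, with $u(\cdot,0)=u_0$. The metric induced by $\hat g$ is
\[\hat g_{ij}=h_{ij}(x,u^1)-\psi^2D_iu^1D_ju^1+D_iu^2D_ju^2 .\]
Let $\partial_\infty\Omega$ and $\partial_\Si\Omega$ be the parts of $\partial\Omega$ below $\scri$ and $\Si$. We have $\bH=\rho^2\hat\bH+n\rho(\hat\n\rho)^\perp$ and $d\tau(\mu)=dz(\mu)=0$. So, up to tangential diffeomorphisms, the flow is
\begin{equation}\label{graphMCF}
\begin{cases}
\partial_tu=\rho^2\hat g^{ij}D^2_{ij}u+\rho B(x,u^1,Du)&\text{in }\Omega\setminus\partial_\infty\Omega,\\
\mu^i(x,u^1)D_iu=0&\text{on }\partial_\Si\Omega .
\end{cases}
\end{equation}
Here $B$ is smooth up to $\partial\Omega$ for transverse $Du$. Derivatives of $u$ are measured with $h_0$. The normal part of $\partial_tu^1\partial_\tau+\partial_tu^2\xi$ is $\bH$, and so
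\begin{equation}\label{speeds}
\bH_\pm=\partial_tu^2\mp\psi f_\pm\partial_tu^1 .
\end{equation}

Let $\rho_0=\rho(\cdot,0)$ and $w=(u-u_0)/\rho_0$. We take norms of $w$ in the metric $\rho_0^{-2}h_0$, which is complete and has bounded geometry. By a \emph{solution on $[0,T)$} we mean one for which, on each $[0,T']$ with $T'<T$, the functions $f_\pm$ are bounded and $w$ has finite $C^{2+\alpha,1+\alpha/2}$ norm. In particular $u$ extends continuously to $\partial_\infty\Omega$, where it equals $u_0$.

\begin{prop}\label{shorttime}
There is a unique solution on a maximal interval $[0,T)$, and it is smooth for $t>0$. If $u^1$, $w$, $f_\pm$ and $\rho|D^2u|$ are bounded on $[0,T)$, then $T=\infty$ and each derivative of $w$ is bounded for $t\geq1$.
\end{prop}
\begin{proof}
In the charts $x=x_0+\rho_0(x_0)x'$, the system for $w$ is uniformly parabolic, with coefficients which are smooth uniformly in $x_0$. Its linearisation consists of two scalar oblique derivative problems, coupled only in lower order terms. The initial value $w=0$ satisfies the boundary condition. Scalar Schauder theory \cite{Lieberman} and the contraction principle therefore give short time existence, uniqueness and smoothness.

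Under the stated bounds, $Dw$, $D^2w$ and $\partial_tw$ are bounded in these charts. Hence $Dw$ is Lipschitz in the parabolic distance, and the coefficients are uniformly H\"older. Schauder estimates for each component bound all derivatives of $w$ away from $t=0$, so the solution extends past any finite $T$.
\end{proof}

\begin{remark}\label{bend}
Perpendicularity of $\Gamma_0$ does not restrict $\gamma$. Given any smooth transverse graph $u$, let $d$ be the distance to $\partial\Omega$ and let $\hat\mu$ extend the $\hat h$-unit normal of $\partial M$ along the graph. Replace $u$ by $u-\e\,\eta(d/\e)D_{\hat\mu}u/D_{\hat\mu}d$, where $\eta$ has compact support, $\eta(0)=0$, $\eta'(0)=1$ and $-\delta\leq\eta'\leq1$. For small $\delta$ and then small $\e$, this is a compatible initial surface with the same boundary.
\end{remark}

From now until the end of the proof of Theorem \ref{main}, we assume that $u^1$ is bounded on $[0,T)$. The positive constants $c$ and $C$ may depend on this bound, the spacetime and $\Gamma_0$, but not on $t$ or $T$. Since $S_t$ is spacelike, we already have $|Du^1|\leq C$.

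\section{Comparison solutions}\label{CS}

Let $\cL=\partial_t-\Delta+2\ip{\n\log\rho}{\n\,\cdot\,}$. A smooth ambient function $\varphi$ satisfies $(\partial_t-\Delta)\varphi=-\tr_{\Gamma_t}\ov\n^2\varphi$ along \eqref{MCF}. The conformal transformation law for the Hessian turns this into
\begin{equation}\label{ambient}
\cL\varphi=-\rho^2\hat g^{ij}\hat\n^2_{ij}\varphi+n\rho\,\hat g(d\rho,d\varphi).
\end{equation}
In particular $\cL z=0$. Since also $\n_\mu z=0$, the maximum principle gives $|u^2|\leq C$. For $\varphi$ smooth up to $\scri$ we then have
\begin{equation}\label{ambient2}
|\n\varphi|\leq C\rho v,\qquad \cL\varphi=n\rho\,\hat g(d\rho,d\varphi)+O(\rho^2v^2).
\end{equation}

Light cones with vertex on $\scri$ are barriers for extremal surfaces \cite{Wall,HHLR}. We need the corresponding fact for the flow. For $q\in J^+(p)\subset M$, let $\hat d(p,q)$ be the supremum of the $\hat h$-lengths of Lipschitz causal curves from $p$ to $q$. By the limit curve theorem, $J^+(p)$ is closed, the supremum is attained, and $\hat d(p,\cdot)$ is upper semicontinuous.

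\begin{prop}\label{cones}
For $p\in\scri_M\cap J^-(S_0)$, either sign, and all $t$,
\[\pm z+\hat d(p,\cdot)\leq\max_{S_0\cap J^+(p)}\big(\pm u_0^2+\hat d(p,\cdot)\big)\qquad\text{on }\Gamma_t\cap(J^+(p)\times\R).\]
The same holds with the time orientation reversed.
\end{prop}
\begin{proof}
Take the upper sign. If the claim fails, then for some $\e>0$ and $T'<T$ the maximum of $z+\hat d(p,\cdot)-\e t$ for $t\leq T'$ is attained at a time $t_0>0$, over a point $q\in S_{t_0}\setminus\scri_M$. Let $\alpha$ be a maximising curve from $p$ to $q$. We consider only the part of $\alpha$ after its last point on $\scri_M$. In the interior of $M$ it is a causal geodesic.

We first show that it can meet $\Si_M$ only at $q$, and only transversally. Null convexity is conformally invariant, and each causal $U\in T\Si_M$ lifts to a null vector $U+a\xi$. So the second fundamental form of $\Si_M$ in $\hat h$ is nonnegative on causal vectors. If $d$ is the inward normal coordinate from $\Si_M$, it follows that $\ddot d\leq Cd$ along $\alpha$ just before its first point $q_1$ on $\Si_M$. Gronwall's inequality then excludes $\dot d=0$ at $q_1$.

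Suppose that $\alpha$ continues past $q_1$. Extend $\hat h$ across the boundary and work in a convex neighbourhood of $q_1$. Fix $q_0\in\alpha$ just before $q_1$, and take $q_2\in\alpha$ after $q_1$ and much closer to it. The geodesic from $q_0$ to $q_2$ is $C^1$-close to the one from $q_0$ to $q_1$. So $d$ decreases strictly along it, and it lies in $M$ and misses $q_1$. It is therefore longer than the corresponding part of $\alpha$, which is impossible.

Thus $\alpha$ is a geodesic from $\scri_M$ to $q$. Suppose it is null, and take $q_0\in\alpha$ near $q$. The locally defined squared proper time from $q_0$ vanishes at $q$ and has a nonzero null gradient there. It has positive derivative in some direction along the spacelike $S_{t_0}$, namely $-\mu$ if $q\in\Si_M$. In that direction $\hat d(p,\cdot)$ grows at least like a square root, while $u^2$ is Lipschitz. This contradicts maximality, so $\alpha$ is timelike.

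Let $q_0$ be any interior point of $\alpha$. As $\alpha$ is maximising, no point of $(q_0,q]$ is conjugate to $q_0$. Hence the length $d_{q_0}$ of nearby geodesics from $q_0$ is smooth near $q$. By the reverse triangle inequality, $\varphi-\e t$ has a local maximum at our point, where $\varphi=z+d_{q_0}$. If $q\in\Si_M$ then $\n_\mu\varphi=-\hat h(\dot\alpha,\mu)<0$, which is impossible. So $q$ is interior and $\n\varphi=0$ there.

The level sets of $\varphi$ are light cones, and $k=-\ov\n\varphi$ is an affinely parametrised generator for $\ov g$. At the maximum $k$ is normal to $\Gamma_{t_0}$, so $\tr_{\Gamma_{t_0}}\ov\n k$ is the expansion of the cone. The Raychaudhuri equation and Condition \ref{null} give
\[\e\leq(\partial_t-\Delta)\varphi=\tr_{\Gamma_{t_0}}\ov\n k\leq n\Big(\int_{q_0}^q\rho^{-2}\Big)^{-1},\]
where we integrate in the $\hat h$-proper time of $\alpha$. The integral diverges as $q_0$ tends to $\scri_M$, a contradiction.
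\end{proof}

Take Gaussian coordinates $(\sigma,x')$ about $\gamma_M$ in $\scri_M$, with $x'\in\gamma_M$ and $\sigma$ increasing to the future. Extend them to be constant along the gradient lines of $\rho$. Let $\gamma$ be the graph of $z_\gamma$, and set $\zeta=z-z_\gamma(x')$. Then $\hat g(d\rho,d\sigma)=\hat g(d\rho,d\zeta)=0$, and along $\gamma_M$ we have $\hat h=-d\sigma^2+d\rho^2+\hat h|_{\gamma_M}$.

Since $|Du^1|\leq C$, the points of $\Gamma_t$ with small $\rho$ lie in this chart and satisfy $|\sigma|\leq C\rho$. At such points
\begin{equation}\label{near}
\rho^2+|\n\sigma|^2\geq c\rho^2v^2,\qquad |\n\rho|^2\leq\rho^2+|\n\sigma|^2+C\rho^3v^2 .
\end{equation}
The first inequality holds because $\hat g+2d\sigma^2$ is Riemannian. The second holds because $\hat g\geq(1-C\rho)d\rho^2-(1+C\rho)d\sigma^2$.

\begin{lemma}\label{decay}
Near $\scri$ we have $|\sigma|+|\zeta|\leq C\rho^2$ on $\Gamma_t$. Moreover $|w|\leq C\rho_0$ on $\Omega\times[0,T)$, and $Du$ extends continuously to $\partial_\infty\Omega\times[0,T)$ with the value $Du_0$.
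\end{lemma}
\begin{proof}
Let $p$ have coordinates $(\sigma,\rho,x')=(-a,0,x')$, with $a>0$ small. The function $\tau-u_0^1$ has timelike gradient near $S_0$, so causal curves from $p$ to $S_0$ have Riemannian length at most $Ca$. Hence $|z-z_\gamma(x')|+\hat d(p,\cdot)\leq La$ on $\Gamma_0\cap(J^+(p)\times\R)$, for a constant $L\geq1$. Adding the two inequalities of Proposition \ref{cones} gives $\hat d(p,\cdot)\leq La$ on $S_t\cap J^+(p)$.

Take $(\sigma,\rho,x')\in S_t$ with $\sigma>0$ and $\rho$ small, and choose $a=\sigma/L^2$. Comparison with the coordinate segment from $p$ gives $(\sigma+a)^2-\rho^2-C\rho^3\leq L^2a^2$. Therefore
\[(1+L^{-2})\sigma^2\leq\rho^2+C\rho^3 .\]
Time reversal gives the same for $\sigma<0$.

Let $\delta=1/(2L^2)$ and $\beta=\rho^2-(1+\delta)\sigma^2$. For $\rho\leq\rho_1$, with $\rho_1$ small, we have $\beta\geq c\rho^2$ on $\Gamma_t$. By \eqref{ambient2} and \eqref{near}, and since $n\geq2$,
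\begin{align*}
\cL\beta&\geq2n\rho^2-2|\n\rho|^2+2(1+\delta)|\n\sigma|^2-C\rho^3v^2\\
&\geq2(n-1)\rho^2+2\delta|\n\sigma|^2-C\rho^3v^2\geq c\rho^2v^2 .
\end{align*}
Also $|\cL\sigma|+|\cL\zeta|\leq C\rho^2v^2$. For large $K$, the functions $K\beta\pm\sigma$ and $K\beta\pm\zeta$ are thus strict supersolutions. They vanish at $\rho=0$ and are positive at $\rho=\rho_1$. They are nonnegative at $t=0$ because $\Gamma_0$ is perpendicular to $\scri$. So they stay nonnegative.

This proves the first claim. The second follows because $\partial_\tau\sigma>0$ near $\gamma_M$ and $u$ is bounded. On each $[0,T']$, interpolation with the bound on $D^2w$ shows that $Dw\to0$ uniformly as $\rho_0\to0$. This gives the last claim.
\end{proof}

\section{Evolution equations and boundary identities}\label{EE}

Let $e_i$ be an orthonormal frame on $\Gamma_t$, with repeated indices summed. We write $A_{ij}=(\ov\n_{e_i}e_j)^\perp$, $(\chi_\pm)_{ij}=-\ip{A_{ij}}{\ell_\pm}$ and $\ov R(X,Y)=[\ov\n_X,\ov\n_Y]-\ov\n_{[X,Y]}$. For a normal field $Y$ we define
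\begin{align*}
\cJ Y&=\n_t^\perp Y-\Delta^\perp Y-\ip{Y}{A_{ij}}A_{ij}-(\ov R(Y,e_i)e_i)^\perp,\\
\cB Y&=\n^\perp_\mu Y-(\ov\n_Y\mu)^\perp\qquad\text{on }\Gamma_t\cap\Si .
\end{align*}

\begin{lemma}\label{jacobi}
We have $\cJ\bH=0$ and $\cB\bH=0$. If $X$ is an ambient vector field tangent to $\Si$, and $\nu$ is any normal vector of $\Gamma_t$, then
\begin{align*}
\cJ X^\perp&=2\ip{\ov\n_{e_i}X}{e_j}A_{ij}-\big(\ov\n^2_{e_i,e_i}X+\ov R(X,e_i)e_i\big)^\perp,\\
\ip{\cB X^\perp}{\nu}&=\ip{\ov\n_\mu X}{\nu}+\ip{\ov\n_\nu X}{\mu}.
\end{align*}
Both expressions vanish if $X$ is a Killing field.
\end{lemma}
\begin{proof}
The identity $\cJ\bH=0$ is the usual formula for the first variation of $\bH$. For a normal field $\nu$ we have $(\ov\n_t\nu)^\top=-\ip{\nu}{\n_i^\perp\bH}e_i$. Differentiating $\ip{\mu}{\nu}=0$ in time therefore gives $\cB\bH=0$. In the same way, $\n_t^\perp X^\perp=(\ov\n_\bH X)^\perp-\n^\perp_{X^\top}\bH$.

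We differentiate $\n_i^\perp X^\perp=(\ov\n_{e_i}X)^\perp-A(e_i,X^\top)$ and use the Codazzi equation to get
\begin{align*}
\Delta^\perp X^\perp&=\big(\ov\n^2_{e_i,e_i}X+\ov\n_\bH X+\ov R(X^\top,e_i)e_i\big)^\perp\\
&\qquad-2\ip{\ov\n_{e_i}X}{e_j}A_{ij}-\n^\perp_{X^\top}\bH-\ip{X}{A_{ij}}A_{ij}.
\end{align*}
Subtraction gives the formula for $\cJ X^\perp$.

On $\Si$ the vector $X^\top$ is tangent to $\partial\Gamma_t$, so $\ip{A(\mu,X^\top)}{\nu}=A^\Si(X^\top,\nu)$. Hence $\ip{\cB X^\perp}{\nu}=\ip{\ov\n_\mu X}{\nu}-A^\Si(X,\nu)$. Finally $A^\Si(X,\nu)=-\ip{\ov\n_\nu X}{\mu}$, because $X$ and $\nu$ are tangent to $\Si$.
\end{proof}

The two null lines are parallel in the normal bundle, so $\n^\perp\ell_\pm=\omega_\pm\otimes\ell_\pm$ for one-forms $\omega_\pm$. We set
\begin{gather*}
\cP_\pm=\partial_t-\Delta+2\omega_\pm(e_i)\n_i,\\
c_\pm=y\big(|\chi_\pm|^2+\ov\Ric(\ell_\pm,\ell_\pm)\big),\qquad b_\pm=yA^\Si(\ell_\pm,\ell_\pm).
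\end{gather*}
Condition \ref{null} gives $c_\pm\geq y|\chi_\pm|^2$ and $b_\pm\geq0$.

\begin{lemma}\label{coop}
Every normal field $Y$ satisfies
\[\ip{\cJ Y}{\ell_\pm}=\cP_\pm Y_\pm+c_\pm(Y_\pm-Y_\mp),\qquad\ip{\cB Y}{\ell_\pm}=\n_\mu Y_\pm+b_\pm(Y_\pm-Y_\mp).\]
\end{lemma}
\begin{proof}
We have $\ip{\n^\perp Y}{\ell_+}=dY_+-\omega_+Y_+$ and $\ip{\ov R(\ell_+,e_i)e_i}{\ell_+}=\ov\Ric(\ell_+,\ell_+)$. With \eqref{frame} these give
\[\ip{\cJ Y}{\ell_+}=\cP_+Y_+-c_+Y_-+mY_+,\qquad\ip{\cB Y}{\ell_+}=\n_\mu Y_+-b_+Y_-+m'Y_+,\]
where $m$ and $m'$ do not depend on $Y$. The choice $Y=\xi^\perp$ has $Y_\pm=1$, so Lemma \ref{jacobi} shows that $m=c_+$ and $m'=b_+$. The other sign is identical.
\end{proof}

\begin{lemma}\label{speed}
The function $\Theta(t)=\max_\pm\sup_{\Gamma_t}|\bH_\pm|$ is nonincreasing. If it equals a constant $m>0$ on $[t_1,t_2]$, then one of the four functions $\bH_\pm$, $-\bH_\pm$ is identically $m$ on that interval.
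\end{lemma}
\begin{proof}
By \eqref{speeds}, $\bH_\pm=O(\rho_0)$ on compact time intervals. So a positive maximum $m$ of the four functions over $[t_1,t_2]$ is attained away from $\scri$. Suppose that $\bH_+$ attains it at a time $t>t_1$. By Lemmas \ref{jacobi} and \ref{coop},
\[(\cP_++c_+)(\bH_+-m)=c_+(\bH_--m)\leq0,\qquad(\n_\mu+b_+)(\bH_+-m)\leq0 .\]
The strong maximum principle and the Hopf lemma give $\bH_+\equiv m$ on $[t_1,t]$. The other three cases are the same, and both claims follow.
\end{proof}

\section{Gradient estimates}\label{GE}

Let $f=\max\{f_+,f_-\}$. We first derive a scalar inequality for whichever gradient function is the larger.

\begin{lemma}\label{evolf}
Let $F=\log f_+$. There is a constant $C_0$ such that $\n_\mu F\leq C_0$ on $\Si$, and such that
\[\cL F\leq C_0v^2\]
at every point where $f_+\geq f_-$ and either $\rho f_+\geq1$ or $|\n F|\leq v$. The same holds with $+$ and $-$ exchanged.
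\end{lemma}
\begin{proof}
Write $\chi=\chi_+/(\rho f_+)$. We apply Lemma \ref{coop} to $Y=V^\perp$, for which $Y_+=-f_+$ and $Y_-=f_-$. Lemma \ref{jacobi} and Remark \ref{tensors} give
\[\cP_+f_++c_+(f_++f_-)\leq Cf_+v^2(|\chi|+1),\qquad\n_\mu f_++b_+(f_++f_-)\leq Cf_+ .\]
The boundary estimate follows from $b_+\geq0$. Where $f_+\geq f_-$, equation \eqref{tilt} yields
\begin{equation}\label{good}
c_+\Big(1+\frac{f_-}{f_+}\Big)\geq\frac{v^2}2\Big(\frac{f_+}{f_-}+1\Big)|\chi|^2\geq v^2|\chi|^2 .
\end{equation}
Hence $\cP_+F\leq-v^2|\chi|^2+|\n F|^2+Cv^2(|\chi|+1)$.

To remove $\omega_+$ we differentiate $f_+=-\ip{V}{\ell_+}$, which gives
\[\omega_+(e_i)=\n_iF+\chi(e_i,\rho V^\top)+O(v).\]
Let $\kappa$ be the operator norm of $\chi$. Since $|\rho V^\top|\leq v$ and $|\n\log\rho|\leq Cv$, we obtain
\begin{equation}\label{LF}
\cL F\leq-v^2|\chi|^2-|\n F|^2+2v\kappa|\n F|+Cv|\n F|+Cv^2(|\chi|+1).
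\end{equation}
If $|\n F|\leq v$, the claim follows from Young's inequality.

If $\rho f_+\geq1$, then $|\tr\chi|=|\bH_+|/(\rho f_+)\leq C$ by Lemma \ref{speed}. As in \cite{Bartnik,Lambert}, the Cauchy--Schwarz inequality gives $(1+\frac1n)\kappa^2\leq|\chi|^2+(\tr\chi)^2$. Therefore
\[2v\kappa|\n F|\leq\frac{2n+1}{2n+2}v^2(|\chi|^2+C)+\frac{2n}{2n+1}|\n F|^2 .\]
Negative multiples of $v^2|\chi|^2$ and $|\n F|^2$ remain in \eqref{LF}, and they absorb the linear terms at the cost of $Cv^2$. Time reversal exchanges $f_+$ and $f_-$.
\end{proof}

An exponential of the time function is not a sufficient weight here. The function $f$ can be large while $v$ is close to $1$, and $\n\tau$ degenerates at $\scri$. The next lemma deals with both difficulties.

\begin{lemma}\label{weight}
There are a constant $f_1$ and a function $\Psi$ on the flow, smooth where $\rho>0$ and $t>0$ and continuous up to $\scri$, such that $|\Psi|\leq C$, $|\n\Psi|\leq C\rho v$, $\n_\mu\Psi=-1$ on $\Si$, and
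\[\cL\Psi\leq-v^2\qquad\text{wherever }f\geq f_1 .\]
\end{lemma}
\begin{proof}
By Condition \ref{foliation}, $\hat g(d\rho,d\tau)=O(\rho)$, so $|\cL\tau|\leq C\rho^2v^2$. Using \eqref{heights}, we fix $\lambda$ so large that $\cL e^{\lambda\tau}\leq\rho^2(2K-2cv^2)$ for some $K,c>0$. Let $W=e^{\lambda\tau}+Kz^2$. Since $\cL z=0$, equation \eqref{heights} gives
\begin{equation}\label{LW}
\cL W\leq\rho^2v^2\Big(-2c+\frac{2K}{f_+f_-}\Big)\leq-c\rho^2v^2
\end{equation}
when $f$ is large. On $\Si$ we have $\n_\mu W=0$.

Near $\scri$ let $Q=(\sigma^2+\zeta^2)/\rho^2$. By Lemma \ref{decay}, the ratio $a=\sigma/\rho$ is $O(\rho)$. It satisfies
\[\rho\n a=\n\sigma-a\n\rho,\qquad\rho\cL a=\cL\sigma-a\cL\rho+2\ip{\n a}{\n\rho}.\]
By \eqref{ambient2} we have $\n a=\rho^{-1}\n\sigma+O(\rho v)$ and $|\cL a|\leq Cv^2$. The same applies to $\zeta/\rho$. Hence $Q\leq C\rho^2$, $|\n Q|\leq C\rho v$ and
\[\cL Q\leq-2E+C\rho v^2,\qquad\text{where }E=\rho^{-2}\big(|\n\sigma|^2+|\n\zeta|^2\big).\]

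If $E$ is small, the tangent plane is within $C\sqrt E$ of $\ker d\sigma\cap\ker d\zeta$. These planes form a compact family of transverse planes, so $f$ is then bounded. Thus $E\geq c$ when $f$ is large, and \eqref{near} improves this to $E\geq cv^2$. It follows that $\cL Q\leq-cv^2$ when $f$ is large and $\rho$ is small. For a cutoff $\eta(\rho)$ equal to $1$ near $\scri$ and with small support, we conclude that
\begin{equation}\label{LQ}
\cL(\eta Q)\leq-cv^2+C\rho^2v^2
\end{equation}
at all points where $f$ is large. If $\scri$ is empty, this holds with $\eta Q=0$.

Finally, let $\phi$ be a smooth function on $M$ which vanishes near $\scri_M$ and has $d\phi(\mu)=-1$ on $\Si$. Then $|\cL\phi|\leq C\rho^2v^2$. By \eqref{LW} and \eqref{LQ}, we may take $\Psi=\phi+K_1\eta Q+K_2W$, with first $K_1$ and then $K_2$ large.
\end{proof}

\begin{theorem}\label{Gradest}
We have $f_\pm\leq C$ on $[0,T)$.
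\end{theorem}
\begin{proof}
Fix $T'<T$. By Lemma \ref{decay}, the function $G=\log f+(C_0+1)\Psi$ is continuous on $\Omega\times[0,T']$. It is bounded by the data at $t=0$ and on $\partial_\infty\Omega$. Suppose that its maximum is attained elsewhere, at a point where, say, $f=f_+$. Then $F+(C_0+1)\Psi$ also has a maximum there. On $\Si$ its outward derivative is at most $-1$, so the point is interior.

At this point $|\n F|=(C_0+1)|\n\Psi|\leq C_1\rho v$. Suppose that $f\geq\max\{f_1,C_1\}$. Then either $\rho f_+\geq1$, or $\rho<1/C_1$ and $|\n F|\leq v$. Lemmas \ref{evolf} and \ref{weight} give
\[0\leq\cL\big(F+(C_0+1)\Psi\big)\leq-v^2,\]
which is false. So $f\leq\max\{f_1,C_1\}$ at the maximum. Since $\Psi$ is bounded, $G$ and $f$ are bounded independently of $T'$.
\end{proof}

For a system, a gradient bound does not in general imply higher estimates. We obtain them from a Liouville theorem, whose proof adapts the curvature estimate for graphs of Ecker and Huisken \cite{EH}.

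\begin{lemma}\label{Liouville}
Let $u:\R^n\times(-\infty,0]\to\R^2$ be a smooth transverse graphical flow in $\R^{n+2}_1$, with $\xi$ a constant vector. If $f_\pm$ and all derivatives of $Du$ are bounded, then $D^2u=0$.
\end{lemma}
\begin{proof}
Let $a_\pm=|\chi_\pm|$. Constant vectors are Killing fields, so by Lemmas \ref{jacobi} and \ref{coop} the Cartesian components of $\ell_\pm$ satisfy $\cP_\pm\ell_\pm+c_\pm(\ell_\pm-\ell_\mp)=0$. In the Euclidean norm $\|\cdot\|$ we have
\[\textstyle\sum_i\|\ov\n_{e_i}\ell_\pm\|^2\geq\ip{\ov\n_{e_i}\ell_\pm}{\ov\n_{e_i}\ell_\pm}=a_\pm^2 .\]
Choose $\Lambda$ so that $N_\pm=\Lambda-\|\ell_\pm\|^2\geq1$. Convexity of $\|\cdot\|^2$ gives
\begin{equation}\label{super}
\cP_\pm N_\pm+c_\pm(N_\pm-N_\mp)\geq2a_\pm^2 .
\end{equation}

In flat space, and in an evolving orthonormal frame,
\begin{align*}
(\n_t-\Delta)A_{ij}-\ip{A_{ij}}{A_{pq}}A_{pq}
&=\ip{A_{iq}}{A_{qp}}A_{pj}+\ip{A_{jq}}{A_{qp}}A_{pi}\\
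&\qquad-2\ip{A_{ip}}{A_{jq}}A_{pq}.
\end{align*}
See \cite{AB}; the derivation uses only the Gauss, Codazzi and Ricci equations, and is valid in any normal signature. We pair this with $-\ell_+$. The left side is treated as in Lemma \ref{coop}, and the right side is expanded using \eqref{frame}. The result is
\[\cP_+\chi_++c_+(\chi_+-\chi_-)=y\big(2\chi_+\chi_-\chi_+-\chi_+^2\chi_--\chi_-\chi_+^2\big).\]
The right side is orthogonal to $\chi_+$. By the Kato and Cauchy--Schwarz inequalities, and by symmetry,
\begin{equation}\label{sub}
\cP_\pm a_\pm+c_\pm(a_\pm-a_\mp)\leq0\qquad\text{where }a_\pm>0 .
\end{equation}

Suppose that $R=\max_\pm\sup a_\pm/N_\pm$ is positive. After passing to a smooth limit of translates of the flow, we may assume that $R$ is attained, say by $a_+/N_+$. At that point $a_+-RN_+$ has its maximum value zero. By \eqref{super} and \eqref{sub},
\[0\leq\cP_+(a_+-RN_+)\leq c_+(a_--RN_-)-2Ra_+^2<0 .\]
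So $R=0$ and the second fundamental form vanishes.
\end{proof}

\begin{cor}\label{longtime}
We have $T=\infty$, and each derivative of $w$ is bounded for $t\geq1$.
\end{cor}
\begin{proof}
By Proposition \ref{shorttime}, Lemma \ref{decay} and Theorem \ref{Gradest}, it is enough to bound $\rho|D^2u|$. If it is unbounded, choose $(x_j,t_j)$ at which its value $\lambda_j\to\infty$ is at least half its supremum over $[0,t_j]$. Let $\rho_j$ be the value of $\rho$ there, and let $r_j=\rho_j/\lambda_j$. In a chart of $\Omega$ about a limit point of the $x_j$, put
\[u_j(x,t)=r_j^{-1}\big(u(x_j+r_jx,\,t_j+\lambda_j^{-2}t)-u(x_j,t_j)\big),\qquad t\leq0 .\]

The initial time and $\partial_\infty\Omega$ recede to infinity, and $\rho/\rho_j\to1$ locally uniformly. The derivatives $Du_j$, $D^2u_j$ and $\partial_tu_j$ are locally bounded by a fixed constant for large $j$. The lower order term of \eqref{graphMCF} becomes $O(\lambda_j^{-1})$. By the Schauder estimates used in Proposition \ref{shorttime}, a subsequence converges smoothly to an ancient flow in Minkowski space. The limit has bounded $f_\pm$, bounded derivatives of $Du$, and $D^2u(0,0)\neq0$.

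The limit is defined over $\R^n$, or over a half space with zero normal derivative on the boundary. In the second case even reflection gives an entire classical solution, which is again smooth with bounded derivatives. Both cases contradict Lemma \ref{Liouville}.
\end{proof}

\section{Convergence and uniqueness}\label{CT}

\begin{proof}[Proof of Theorem \ref{main}]
A spacelike graph over $\Omega$ is acausal, because $\tau-u^1$ increases strictly at each of its zeros along a future causal curve. So $S_t$ avoids $I^\pm(\gamma_M)$, which proves the sufficient condition for confinement. Theorem \ref{Gradest} and Corollary \ref{longtime} give a uniformly transverse flow for all time.

Given $t_j\to\infty$, a subsequence of $u(\cdot,t+t_j)$ converges to a bounded eternal solution $u_*$. By Lemma \ref{speed}, $\Theta(t)$ decreases to some $m\geq0$. Since $|\bH_\pm|\leq C\rho_0$ for $t\geq1$, the limit flow has $\Theta\equiv m$.

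Suppose that $m>0$. By Lemma \ref{speed}, one of $\bH_\pm$ is identically $m$ or $-m$ on $(-\infty,0]$, and the other has modulus at most $m$. By \eqref{speeds},
\[\bH_--\bH_+=\psi(f_++f_-)\partial_tu_*^1,\]
so $\partial_tu^1_*$ does not change sign for $t\leq0$. As $u_*^1$ is bounded, $\partial_tu_*^1(x,\cdot)$ is integrable on $(-\infty,0]$ for each $x$. Then \eqref{speeds} shows that $\partial_tu_*^2$ is $\pm m$ plus an integrable function. This contradicts the boundedness of $u^2_*$.

Hence $m=0$, and $u_*$ describes a stationary extremal surface $\Gamma_\infty$. Its behaviour at $\scri$ follows from $|w|\leq C\rho_0$ by interpolation. It lies in $S_\infty\times\R$, which is spacelike and acausal. The translates of $\Gamma_\infty$ in $z$ foliate $S_\infty\times\R$ by minimal hypersurfaces. Their unit normal is divergence free and tangent to $\Si$, so it calibrates $\Gamma_\infty$.
\end{proof}

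\begin{proof}[Proof of Theorem \ref{AdS}]
We write $X^2=X\cdot X$ for the Minkowski square.

\emph{Existence.} On $\{X^2>0,\ r\geq0\}$ put $X=e^zp$ with $p^2=1$. The AdS metric takes the form \eqref{metric}, where $M$ is half of de Sitter space, $\hat h=-d\tau^2+\cosh^2\tau\,g_{S^n_+}$ and $\rho=r(p)$. The flow of $\xi$ is dilation, $\Si$ is empty, and both Conditions hold.

In the conformal time $\arctan\sinh\tau$, the set $\gamma_M$ is the graph of a function on the equator $S^{n-1}$ with gradient less than $1$. Extend it to a thin band, constant along meridians. Then extend it to $S^n_+$ with the same range and with Lipschitz constant less than $1$, and smooth it outside a smaller band. With any smooth extension of $z_\gamma$, Remark \ref{bend} gives a compatible initial surface.

Let $\Phi=a+b\cdot X+cX^2$, with $a,c\in\R$ and $b$ tangent to $\{r=0\}$. Formula \eqref{ambient} holds for any conformal factor. With $r$ in place of $\rho$ and the flat metric in place of $\hat g$, it reads
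\begin{equation}\label{quadric}
(\partial_t-\Delta)\Phi+2\ip{\n\log r}{\n\Phi}=-2ncr^2+2ncr^2=0 .
\end{equation}
So the functions $X^2=e^{2z}$ and $X^0=e^z\sinh\tau$ stay within their initial ranges. Thus $\tau$ is bounded, and Theorem \ref{main} provides $\Gamma$. Convergence of the whole flow will follow from uniqueness.

\emph{Reduction of uniqueness.} Let $\Gamma'$ be another surface as in the statement. By \eqref{quadric}, any $\Phi$ which is positive on $\gamma$ is positive on the closures $\ov\Gamma$ and $\ov{\Gamma'}$. This applies to $X^2$. We claim that
\begin{equation}\label{separated}
(e^sP-X')^2>0\qquad\text{for all }s\neq0,\ P\in\ov\Gamma,\ X'\in\ov{\Gamma'} .
\end{equation}
The cone $\bigcup_se^s\Gamma$ is a graph over the spatial half space. A point off this cone is timelike related to an open subset of it. So \eqref{separated} implies that $\Gamma'$ has image in $\Gamma$, and properness implies that the image is all of $\Gamma$.

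Inequality \eqref{separated} holds for large $|s|$. It holds for $P,X'\in\gamma$, because $p\cdot p'<1$ for distinct $p,p'\in\gamma_M$. By \eqref{quadric} it then holds whenever one of $P,X'$ lies in $\gamma$. Suppose that it fails. After applying the isometry $z\mapsto-z$ if necessary, there is a largest $s_0>0$ for which it fails. Then $(X-X')^2\geq0$ on $e^{s_0}\Gamma\times\Gamma'$. The set $Z$ of points $X'\in\Gamma'$ at which equality occurs for some $X$ is nonempty and compact.

We show that $Z$ is open. Then $\Gamma'$ has a compact component, which is impossible since $\Delta(1/r)=n/r>0$ on $\Gamma'$.

\emph{Contact points are not focal.} Let $(X,X')$ be a contact pair and let $k=X'-X$. Then $k$ is zero, or is null and normal to both surfaces. Suppose that $k\neq0$, and identify both tangent spaces with $k^\perp/k$. Let $r,r'$ be the values of the coordinate $r$ at $X,X'$. By extremality, the flat second fundamental forms $-k\cdot A$ of the two surfaces are
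\[\chi+\frac{r'-r}rI\qquad\text{and}\qquad\chi'+\frac{r'-r}{r'}I,\]
with $\chi,\chi'$ trace free. The Hessian of $\frac12(X-X')^2$ in the direction $(ra,r'a')$ is
\[rr'|a-a'|^2+r^2\chi(a,a)-r'^2\chi'(a',a')\geq0 .\]
Its restriction to the diagonal $a=a'$ is trace free, and so vanishes. The diagonal therefore lies in the kernel of the Hessian, which forces $\chi=0$. Hence $e^{s_0}\Gamma$ has no focal point on the segment $[X,X']$.

\emph{The contact set is open.} Choose a null normal field $\ell$ of $\Gamma$, scaled so that $P\cdot\ell(P)=\frac12P^2$, such that $k$ is a multiple of $\ell(e^{-s_0}X)$. The map
\[(s,P,\lambda)\mapsto e^s(P+\lambda\ell(P))\]
is a local diffeomorphism at the parameters of the contact. Indeed, there is no focal point, and $(P+\lambda\ell)\cdot\ell\neq0$. So $s$ and $\lambda$ are smooth functions near $X'$.

The point $P+\lambda\ell$ has zero squared distance from both $P$ and $(1+\lambda)P$. By maximality of $s_0$, on $\Gamma'$ near $X'$ we have
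\[s+\log(1+\lambda_+)\leq s_0,\qquad\lambda_+=\max\{\lambda,0\}.\]
In particular $s|_{\Gamma'}$ has a local maximum $s_0$ at $X'$, and $\lambda_+\leq C(s_0-s)$.

The level sets of $s$ are null hypersurfaces, with affine generator $\ov\n s$ pointing towards increasing $\lambda$. Their expansion is $\ov\Delta s$. It vanishes at $\lambda=0$ and is nonincreasing in $\lambda$, so $\ov\Delta s\geq-C\lambda_+$. Moreover $\ov\n^2s(\ov\n s,\cdot)=0$, and $\ov\n s$ is within $C|\n s|$ of a null normal of $\Gamma'$. Hence on $\Gamma'$
\[\Delta s=\tr_{\Gamma'}\ov\n^2s\geq\ov\Delta s-C|\n s|\geq-C(s_0-s)-C|\n s| .\]
The strong maximum principle gives $s\equiv s_0$ near $X'$, so $Z$ is open.
\end{proof}

Our second application is to a spacetime with singularities. The eternal black brane of mass $m>0$ is the Kruskal extension of \eqref{metric} with
\[\hat h=-\phi\,d\mathsf t^2+\phi^{-1}d\rho^2+|dx|^2,\qquad\phi=1-m\rho^{n+1},\]
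where $x$ lies in a flat torus $T^{n-1}$. It is an Einstein spacetime and $\scri$ has two components. Hartman and Maldacena \cite{HM} found the extremal surfaces which join flat cuts of these components.

\begin{cor}\label{brane}
On each component of $\scri$, choose any smooth functions $\mathsf t_\gamma,z_\gamma$ on $T^{n-1}$ with $|D\mathsf t_\gamma|<1$. Then the two surfaces $\{\mathsf t=\mathsf t_\gamma,\ z=z_\gamma\}$ together bound a connected, embedded, acausal extremal surface.
\end{cor}
\begin{proof}
In each exterior take the hypersurface $\mathsf t=\eta(\rho)\mathsf t_\gamma(x)$, where $0\leq\eta\leq1$, with $\eta=1$ near $\scri$ and $\eta=0$ near the horizon. It is spacelike if $(\phi\eta'\mathsf t_\gamma)^2+|D\mathsf t_\gamma|^2<1$. This can be arranged because $\int d\rho/\phi$ diverges at the horizon. The two pieces join smoothly to form $S_0$, and Remark \ref{bend} gives $\Gamma_0$.

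We have $\hat\n^2\rho=\frac12\phi'(\hat h-|dx|^2)$. At a critical point of $\rho$ on $\Gamma_t$ with $\phi<0$, the tangent plane lies in the spacelike hyperplane $\ker d\rho$. So the $\hat g$-trace of $\hat h-|dx|^2$ over it lies in $[0,1]$, and \eqref{ambient} gives
\[\cL\rho\leq\rho\Big(n-\frac{n-1}2m\rho^{n+1}\Big).\]
This is negative for large $\rho$, so $\rho$ is bounded along the flow and $S_t$ keeps away from the singularities. Since $S_t$ avoids $I^\pm(\gamma_M)$, both Kruskal coordinates are bounded on it. Thus $S_t$ stays in a compact set, and Theorem \ref{main} applies.
\end{proof}

\end{document}
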